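\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\overline{\C}}
\newcommand{\Rat}{\mathbf{Rat}^{\pmb\mu}_d}
\newcommand{\Pol}{\mathbf{Pol}^{\pmb\mu}_d}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Crit}{\mathrm{Crit}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Transversality for summable critical orbits]{Transversality for summable critical orbits of rational maps: the general case}
\author{Claude}
\date{Autonomous unpublished manuscript}

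\begin{abstract}
We prove that the summable critical orbits of a rational map unfold transversally, jointly with its critical relations, the multipliers of its non-repelling cycles and the rotation numbers of its Herman rings. Only flexible Latt\`es maps are excluded. Nothing is assumed about the postcritical set or about invariant line fields.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about transversality in the space $\Rat$ of rational maps of degree $d\ge2$ whose $\nu$ distinct critical points have multiplicities $\pmb\mu=(\mu_1,\dots,\mu_\nu)$. For $f\in\Rat$, write $\zeta$ for the largest number of critical points whose orbits are infinite and pairwise disjoint. Levin, Shen and van Strien \cite{LSS} proved that the critical relations of $f$ impose $\nu-\zeta$ independent conditions, unless $f$ is a flexible Latt\`es map. We will extend their theorem to infinite critical orbits.

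A critical point $c$ is called \emph{summable} if $\sum_{n\ge0}\|Df^n(f(c))\|^{-1}<\infty$, where the norm is spherical. For example, every Collet--Eckmann critical point is summable. If $f_t=f+t\dot f+\dots$ is a holomorphic curve in $\Rat$, then the ratio of the parameter derivative to the dynamical derivative along the orbit of such a point has a limit:
\begin{equation}\label{eq:L}
L_c(\dot f)=\lim_{n\to\infty}\frac{\frac{d}{dt}\big|_{t=0}f_t^n(c(f_t))}{Df^{n-1}(f(c))}
=\sum_{n\ge0}\frac{\dot f(f^n(c))}{Df^n(f(c))}.
\end{equation}
In Theorem~\ref{thm:simple} we will show that the covectors $L_c$ are linearly independent whenever $f$ is not a flexible Latt\`es map. In particular, a summable critical point then always makes $f$ unstable. In Theorem~\ref{thm:main} we will show that these covectors are also independent of the critical relations, of the multipliers of non-repelling cycles and of the rotation numbers of Herman rings. A sharpened Fatou--Shishikura inequality follows, see Corollary~\ref{cor:FS}.

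In the joint statement one has to count orbits rather than critical points. For instance, if $c_1,c_2$ are summable and $f(c_1)=f(c_2)$, then $L_{c_1}-L_{c_2}$ is the differential of the relation $g(c_1(g))=g(c_2(g))$.

The inequality $L_c\ne0$ is due to Tsujii \cite{Tsu} for real quadratic Collet--Eckmann maps, and to Levin \cite{Le1} for summable unicritical polynomials. For rational maps, instability was proved by Makienko \cite{Mak} under extra conditions on the orbit of $c$, see also Avila \cite{Av}. Levin \cite{Le3,Le4} proved that the $L_c$ are independent under two hypotheses. The first is that the union of the $\omega$-limit sets is a \emph{C-compact}, meaning that continuous functions on it are uniform limits of rational ones. The second is an approximation property for the closures of certain Herman rings. Astorg \cite{Ast} observed that the first hypothesis can be replaced by the absence of invariant line fields. Maps all of whose critical points in the Julia set are Collet--Eckmann or summable are treated in \cite{AGMV,Le4}.

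Recently Cabrera and Makienko \cite{CM2} obtained instability criteria which also apply to some non-summable orbits. They assume that the postcritical set carries no absolutely continuous invariant probability measure. None of these results covers a map with one Collet--Eckmann critical point whose orbit is dense in the sphere, if nothing is known about the other critical points.

Transversality for multipliers of non-repelling cycles is due to Epstein \cite{Ep1,Ep2} and Levin \cite{Le2}. A combination with summable points, in the C-compact setting, is indicated in \cite{Le3}.

Our proof begins as in \cite{Le3,LSS}: a linear dependence produces a quadratic differential $q$ which is fixed by push-forward. Then $|q|$ is an invariant measure, see \cite{Mak,CM1}; near non-repelling cycles we use a mass balance due to Epstein \cite{Ep1}. The difficulty is that $q$ may have a dense set of poles, and that it may vanish on a set of positive area without vanishing identically.

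The new observation is that summability gives $q$ a Taylor expansion, in the mean, at critical points. It follows that some critical point is a density point of $\{q\ne0\}$. So $f$ is not injective on this set, and typical backward orbits branch. We show that branching forces contraction and univalent pull-backs, in the spirit of Ledrappier \cite{Led}. A blow-up argument as in McMullen \cite[\S3.5]{McM} then makes the line field of $q$ holomorphic on a disc, which is incompatible with infinitely many poles.

We prove nothing about non-summable critical orbits, and we do not rule out invariant line fields. At a parabolic cycle we treat the multiplier, but not the higher invariants considered by Epstein. Polynomials are the subject of Section~\ref{sec:poly}.

\section{Parametrising marked rational maps}\label{sec:marked}

We will use the following result, see \cite[Theorem 2.1]{LSS}.

\begin{theorem}\label{thm:cv}
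The set $\Rat$ is an embedded complex submanifold, of dimension $\nu+3$, of the space of rational maps of degree $d$. The critical points $c_1(g),\dots,c_\nu(g)$ are locally holomorphic on it, and the critical values $g(c_i(g))$ have linearly independent differentials.
\end{theorem}

Fix $f\in\Rat$, with Julia set $J$ and critical set $\Crit=\{c_1,\dots,c_\nu\}$. Choose $\kappa\ge0$ distinct cycles $O_1,\dots,O_\kappa$ with multipliers $0<|\rho_l|\le1$, and a point $c_{\nu+l}$ in each $O_l$. We call $c_1,\dots,c_{\nu+\kappa}$ the \emph{marked points}, and we put
$$Z=O_1\cup\dots\cup O_\kappa,\qquad P=\{f^n(c_i):1\le i\le\nu+\kappa,\ n\ge0\}.$$

A cycle with multiplier $1$ need not move holomorphically with the map. For this reason we take $\Rat\times\CC^\kappa$ as the parameter space. We denote a point of it by $g$, and its last $\kappa$ coordinates by $c_{\nu+1}(g),\dots,c_{\nu+\kappa}(g)$. Let $T$ be the tangent space at $(f,c_{\nu+1},\dots,c_{\nu+\kappa})$. A vector $\tau\in T$ determines velocities $\dot f$ and $\dot c_i$, and those $\dot c_i$ with $i>\nu$ can be chosen freely.

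Choose also $h\ge0$ Herman rings $H_1,\dots,H_h$ from distinct cycles. In each $H_l$ take an invariant circle $\gamma_l$ disjoint from $P$. This is possible because $P$ meets only finitely many such circles. Let $\Gamma$ be the union of the forward images of the $\gamma_l$.

An affine coordinate on the sphere is \emph{admissible} if $\infty$ lies neither in $\Gamma$ nor in the grand orbit of a marked point. Every point is finite in some admissible coordinate. We fix one such coordinate and use it to write derivatives and vector fields. The symbols $\|\cdot\|$ and $\dist$ refer to the spherical metric.

\section{Transversality results for rational maps}

We begin with the special case which involves summable points alone. Recall that $c$ is \emph{active} at $f$ if the maps $g\mapsto g^n(c(g))$ do not form a normal family in any neighbourhood of $f$.

\begin{theorem}\label{thm:simple}
Suppose that $f\in\Rat$ is not a flexible Latt\`es map. Then the covectors $L_c$, where $c$ runs over the summable critical points of $f$, are linearly independent on $T_f\Rat$. In particular, every summable critical point is active, and if there is one then $f$ is not $J$-stable.
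\end{theorem}

The general statement involves three more kinds of covectors on $T$.

\emph{Relations.} A \emph{relation} is a quadruple $(i,j;m,n)$ with $1\le i,j\le\nu+\kappa$, $m,n\ge0$ and $f^m(c_i)=f^n(c_j)$. Its differential is that of the function $g\mapsto g^m(c_i(g))-g^n(c_j(g))$. Let $\cR\subset T^*$ be the span of the differentials of all relations.

\emph{Multipliers.} If $O_l$ has period $k$, let $d\rho_l$ be the differential of $g\mapsto Dg^k(c_{\nu+l}(g))$. Modulo $\cR$ it does not depend on the coordinate.

\emph{Rotation numbers.} If $H_l$ has period $k$, let $w\colon H_l\to\{1<|w|<R\}$ conjugate $F=f^k$ to $w\mapsto\lambda w$. Write the velocity $\dot F$ of $f_t^k$ in this coordinate, and put
$$\Theta_l(\tau)=\frac1{2\pi i}\oint_{\gamma_l}\frac{\dot F(w)}{\lambda w^2}\,dw .$$
This is the derivative of $\log\lambda$ along any curve on which the ring persists with a smoothly varying linearising coordinate.

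\begin{theorem}\label{thm:main}
Suppose that $f\in\Rat$ is not a flexible Latt\`es map. Let $c_1,\dots,c_s$, $s\ge0$, be summable critical points with infinite and pairwise disjoint orbits. Then $\dim\cR=\nu+\kappa-\zeta$, and the covectors
$$L_{c_1},\dots,L_{c_s},\qquad d\rho_1,\dots,d\rho_\kappa,\qquad\Theta_1,\dots,\Theta_h$$
are linearly independent modulo $\cR$.

For a flexible Latt\`es map, $\dim\cR=\nu-1$.
\end{theorem}

\begin{remark}
In other words, $\nu+\kappa-\zeta$ suitably chosen relations define a submanifold of dimension $\zeta+3$, and the $s+\kappa+h$ covectors above remain independent on its tangent space. If $\rho_l\ne1$, then the relation $g^k(c_{\nu+l})=c_{\nu+l}$ merely determines the marked point, and $d\rho_l$ becomes the usual differential of the multiplier. The case $s=\kappa=h=0$ is the main theorem of \cite{LSS}.
\end{remark}

Let $n_{LF}$ be the dimension of the space of $f$-invariant Beltrami differentials supported on $J$.

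\begin{coro}\label{cor:FS}
If $f$ is not a flexible Latt\`es map, then, with the notation above,
$$s+n_{LF}+\kappa+2h\le\zeta .$$
\end{coro}

This should be compared with the inequalities of Shishikura \cite{Sh}, Epstein \cite{Ep1} and Astorg \cite{Ast}. It says that a summable orbit never counts towards a non-repelling cycle, a Herman ring or a line field.

\subsection{How to record critical orbits by weights}

To a function $y\colon P\to\C$ we associate the function
$$a(x)=a_y(x)=\sum_{z\in P,\ f(z)=x}y(z),$$
which vanishes off $P$.

\begin{definition}
We call $y$ a \emph{weight} if $\sum_{x\in P}|y(x)|(1+|f(x)|^2)<\infty$ and
\begin{equation}\label{eq:weight}
a(x)=f'(x)y(x)\quad\text{for every unmarked }x\in P.
\end{equation}
The covector of a weight is
$$\Lambda_y(\tau)=\sum_{x\in P}y(x)\dot f(x)+\sum_{i=1}^{\nu+\kappa}\bigl(f'(c_i)y(c_i)-a(c_i)\bigr)\dot c_i .$$
\end{definition}

The series converges because $|\dot f|\le C(1+|f|^2)$. Note also that $\sum|a(x)|(1+|x|^2)<\infty$. Suppose that there are continuous vector fields $X,\hat X$ on $\CC$ with
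\begin{equation}\label{eq:adapted}
\dot f=X\circ f-f'\hat X,\qquad \dot c_i=\hat X(c_i)\quad(1\le i\le\nu+\kappa).
\end{equation}
Substituting this and using \eqref{eq:weight}, we get
\begin{equation}\label{eq:pair}
\Lambda_y(\tau)=\sum_{x\in P}a(x)\,(X-\hat X)(x).
\end{equation}

There are two basic examples. Let $\mathbf 1_x$ be the indicator function of $\{x\}$, and put
$$y_{i,n}=\sum_{r=0}^{n-1}Df^{n-1-r}(f^{r+1}(c_i))\,\mathbf 1_{f^r(c_i)}.$$
Then $f'y_{i,n}-a_{y_{i,n}}=Df^n(c_i)\mathbf 1_{c_i}-\mathbf 1_{f^n(c_i)}$. So for every relation $(i,j;m,n)$, the function $y_{i,m}-y_{j,n}$ is a weight. By the chain rule, its covector is the differential of the relation.

Next, if $c$ is summable, then
$$y_c=\sum_{n\ge0}\frac{\mathbf 1_{f^n(c)}}{Df^n(f(c))}$$
satisfies $f'y_c=a_{y_c}$ everywhere. So $y_c$ is a weight, and its covector is $L_c$.

The set $P$ is the union of a finite set and $\zeta$ disjoint infinite orbits, which we call \emph{tails}. We choose them so that every point of a tail is unmarked and has exactly one preimage in $P$. On a tail, \eqref{eq:weight} gives $a(f^n(x))=a(x)/Df^n(x)$. Thus either $a$ and $y$ vanish on the tail, or $a$ has no zero on it. In the second case $\|Df^n(x)\|\to\infty$, so the tail lies in $J$. Therefore:
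\begin{equation}\label{eq:tails}
\parbox{0.85\textwidth}{$a$ is non-zero at only finitely many points of the Fatou set. If $y$ has infinite support, then $a$ is non-zero at infinitely many non-preperiodic points of $J$.}
\end{equation}

\subsection{A theorem about weights}

All the results above will be deduced from the next one.

\begin{theorem}\label{thm:general}
Let $y$ be a weight and let $\beta_l,\eta_l\in\C$. Assume that
$$\Lambda:=\Lambda_y+\sum_{l=1}^\kappa\beta_l\,d\rho_l+\sum_{l=1}^h\eta_l\Theta_l$$
vanishes on $T$. If $f$ is not a flexible Latt\`es map, then $y=0$ and all $\beta_l,\eta_l$ are zero.

If $f$ is a flexible Latt\`es map (so that $\kappa=h=0$), the weights with $\Lambda_y=0$ form a space of dimension at most one.
\end{theorem}

\section{Theorems \ref{thm:simple} and \ref{thm:main} follow from Theorem \ref{thm:general}}

\subsection{Proof of Theorem \ref{thm:simple}}
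Take $\kappa=h=0$. If $c$ is summable, then $y_c(c)=1$ and $y_c$ vanishes at the other critical points. So the weights $y_c$ are independent, and by Theorem~\ref{thm:general} so are the $L_c$.

Along a curve with $L_c(\dot f)\ne0$, the spherical norm of $\frac d{dt}|_{t=0}f_t^n(c(f_t))$ tends to infinity by \eqref{eq:L}. Hence $c$ is active. In a $J$-stable family no critical point is active, see \cite[Theorem 4.2]{McM}. \qed

\subsection{Two dimension counts and the proof of Theorem \ref{thm:main}}

\begin{lemma}\label{lem:W0}
The space $W_0$ of finitely supported weights has dimension $\nu+\kappa-\zeta$. It is spanned by the weights of relations.
\end{lemma}

\begin{proof}
Let $P_n=\{f^r(c_i):1\le i\le\nu+\kappa,\ 0\le r\le n\}$. The weights supported in $P_n$ are the solutions of a linear system in $\#P_n$ unknowns, with one equation \eqref{eq:weight} for each unmarked point of $P_{n+1}$.

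A linear dependence between these equations is a function $X$ on $P_{n+1}$ which vanishes at the marked points and satisfies $X\circ f=f'X$ on $P_n$. Following the orbits of the marked points, we see that $X=0$. So the solutions form a space of dimension $\#P_n-\#P_{n+1}+\nu+\kappa$. For large $n$ this is $\nu+\kappa-\zeta$.

Every linear form on $W_0$ can be written as $y\mapsto\sum y(x)\chi(x)$ with $\chi\colon P\to\C$. Assume that it vanishes on the weights of all relations. Then $X(f^n(c_i)):=\sum_xy_{i,n}(x)\chi(x)$ is a well-defined function on $P$. It vanishes at the marked points and satisfies $\chi=X\circ f-f'X$. Hence $\sum y\chi=\sum(a_y-f'y)X=0$ for all $y\in W_0$.
\end{proof}

The second count uses quasiconformal deformations, as in \cite{MS}.

\begin{lemma}\label{lem:qc}
There is a subspace of $T$ of dimension $3+n_{LF}+h$ on which all the covectors $\Lambda_y$, $d\rho_l$ and $\Theta_l$ vanish. It contains the tangent space to the M\"obius conjugacy class.
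\end{lemma}

\begin{proof}
For each $l$, spread the Beltrami differential $w\,d\bar w/(\bar w\,dw)$ from $H_l$ to the grand orbit of $H_l$. Let $\mathcal B$ be spanned by these $h$ differentials and by the invariant ones supported on $J$. The continuous vector fields $X$ with $\bar\partial X\in\mathcal B$ form a space of dimension $3+n_{LF}+h$.

Each such $X$ is the initial velocity of a holomorphic family $\varphi_t$ of quasiconformal maps, with $\varphi_0=\mathrm{id}$ and dilatation $t\bar\partial X$, see \cite{Ahl}. The rational maps $f_t=\varphi_t\circ f\circ\varphi_t^{-1}$, with marked points $\varphi_t(c_i)$, define a vector $\tau_X\in T$. It satisfies \eqref{eq:adapted} with $\hat X=X$.

By \eqref{eq:pair}, $\Lambda_y(\tau_X)=0$. On a ring we have $\dot F(w)=X(\lambda w)-\lambda X(w)$, so $\Theta_l(\tau_X)=0$. The multiplier of an attracting cycle is constant in $t$, because $\varphi_t$ is conformal near the cycle. An indifferent cycle stays indifferent, so its multiplier is a holomorphic function of modulus one, and is constant too.

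It remains to show that $\tau_X=0$ implies $X=0$. If $X\circ f=f'X$, then $X$ vanishes at repelling periodic points, hence on $J$. As $X\in W^{1,2}$, we get $\bar\partial X=0$ almost everywhere on $J$.

On $H_l$ the field $X$ is invariant under rotations. Since $\bar\partial X\in\mathcal B$, it has the form $(b_1\log|w|+b_2)\,w\,\partial_w$. Let $\chi$ be the inverse of $w$, written in a coordinate in which $H_l$ is bounded. Since $X=0$ on $\partial H_l$, the function $(b_1\log|w|+b_2)\chi'(w)$ tends to $0$ at both boundary circles. By the reflection principle, $\chi'$ cannot tend to $0$ at either circle. So $b_1=b_2=0$. Thus $X$ is holomorphic on $\CC$ and vanishes on $J$, whence $X=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:FS}]
By Lemma~\ref{lem:W0}, $\cR=\{\Lambda_y:y\in W_0\}$. The weights $y_{c_1},\dots,y_{c_s}$ have disjoint infinite supports, so they are independent modulo $W_0$. For a map which is not flexible Latt\`es, Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:general}.

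Since $\dim T=\nu+\kappa+3$, the common kernel of $\cR$ and the $s+\kappa+h$ covectors has dimension $3+\zeta-s-\kappa-h$. Comparing with Lemma~\ref{lem:qc} gives the corollary.

A flexible Latt\`es map has $\zeta=0$ and $n_{LF}\ge1$. So $\dim\cR\ge\nu-1$ by Theorem~\ref{thm:general}, and $\dim\cR\le\nu-1$ by Lemma~\ref{lem:qc}.
\end{proof}

\section{A proof of Theorem \ref{thm:general}}

Throughout this section $\Lambda=0$. We identify a quadratic differential $q(z)\,dz^2$ with its coefficient, and we write
$$f^*q=(q\circ f)\,(f')^2,\qquad f_*q(z)=\sum_{f(x)=z}\frac{q(x)}{f'(x)^2}.$$

\subsection{An invariant quadratic differential}
This step adapts the pull-back computation in \cite[\S5]{LSS}.

Assume that \eqref{eq:adapted} holds with $X,\hat X$ holomorphic near $Z\cup\Gamma$, and put $Y=X-\hat X$. For $F=f^k$, the chain rule gives
$$\dot F=\hat X\circ F-F'\hat X+V,\qquad V=\sum_{r=1}^k(Df^{k-r}\circ f^r)\,(Y\circ f^r).$$
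At $b=c_{\nu+l}$ it follows that
$$d\rho_l(\tau)=\dot F'(b)+F''(b)\hat X(b)=V'(b).$$
This equals $\rho_l\sum_{x\in O_l}Y'(x)$ plus a fixed linear combination of the values of $Y$ on $O_l$. On a ring, the term $\hat X(\lambda w)-\lambda\hat X(w)$ contributes nothing to $\Theta_l$, so only $V$ remains. Together with \eqref{eq:pair} this gives $0=\Lambda(\tau)=u(Y)$, where
\begin{equation}\label{eq:u}
u(Y)=\sum_{x\in P}a(x)Y(x)+\sum_{l=1}^\kappa\beta_l\sum_{b\in O_l}\bigl(\rho_lY'(b)+\alpha_bY(b)\bigr)+\oint_\Gamma Y\omega\,dx .
\end{equation}
Here the $\alpha_b$ are constants. Near the orbit of $\gamma_l$, the function $\omega$ is $\eta_l$ times a holomorphic function without zeros. None of these data depends on $\tau$.

Let $\psi_t$ be the flow of a holomorphic vector field $\hat X$ on $\CC$. The curve $f\circ\psi_t^{-1}$, with marked points $\psi_t(c_i)$, satisfies \eqref{eq:adapted} with $X=0$. So \emph{$u$ annihilates holomorphic vector fields.}

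Apply $u$ to the field $x\mapsto1/(z-x)$. For almost every $z$ this defines
\begin{equation}\label{eq:q}
q(z)=\sum_{x\in P}\frac{a(x)}{z-x}+\sum_{l=1}^\kappa\beta_l\sum_{b\in O_l}\Bigl(\frac{\rho_l}{(z-b)^2}+\frac{\alpha_b}{z-b}\Bigr)+\oint_\Gamma\frac{\omega(x)\,dx}{z-x}.
\end{equation}
The series converges in $L^{3/2}_{\rm loc}$. The integral is holomorphic off $\Gamma$. It extends holomorphically across $\Gamma$ from either side, and the two extensions differ by $\pm2\pi i\omega$.

If $M$ is a M\"obius transformation, the vector fields
$$x\mapsto\frac1{(M(z)-M(x))M'(x)}\qquad\text{and}\qquad x\mapsto\frac{M'(z)^{-2}}{z-x}$$
differ by a holomorphic field. Hence $q(z)\,dz^2$ has the form \eqref{eq:q} in every admissible coordinate, which takes care of the point at infinity.

Let $\sigma$ be the measure $|q(z)|\,|dz|^2$, and let $\|q\|$ be its density with respect to spherical area. We have shown that
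\begin{equation}\label{eq:size}
\|q\|\le C\dist(\cdot,Z)^{-2}+(\text{a function in }L^{3/2}(\CC)),
\end{equation}
where the first term is absent if $Z=\emptyset$.

\begin{lemma}
We have $f_*q=q$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\phi$ be smooth, with compact support in $\C\setminus(Z\cup\Gamma\cup f(\Crit)\cup\{f(\infty)\})$. Then $\hat\phi=(\phi\circ f)\overline{f'}/f'$ is smooth, with compact support in $\C\setminus(Z\cup\Gamma)$.

Let $\varphi_t$ and $\psi_t$ be the quasiconformal maps with dilatations $t\phi$ and $t\hat\phi$, normalised to be $z+o(1)$ at $\infty$. Then $\varphi_t\circ f\circ\psi_t^{-1}$ is a holomorphic curve in $\Rat$. We mark it by the points $\psi_t(c_i)$. Its tangent vector satisfies \eqref{eq:adapted} with
$$X(x)=-\frac1\pi\int\frac{\phi(z)}{z-x}|dz|^2,\qquad\hat X(x)=-\frac1\pi\int\frac{\hat\phi(z)}{z-x}|dz|^2,$$
see \cite{Ahl} and \cite[\S5]{LSS}. So $u(X)=u(\hat X)$. By Fubini's theorem and a change of variables,
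$$\int\phi\,q\,|dz|^2=\int\hat\phi\,q\,|dz|^2=\int\phi\,f_*q\,|dz|^2.$$
As $\phi$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Random backward orbits}

For a cycle $O_l$ of period $k$, let $D_r$ be the Euclidean disc of small radius $r$ around $b=c_{\nu+l}$. Let $U_r$ be the union, over all $l$, of the sets $D_r,f(D_r),\dots,f^{k-1}(D_r)$. Put $\Delta_r=U_r\setminus f^{-1}(U_r)$.

Since $|\rho_l|\le1$, we have $|f^k(z)-b|\le|z-b|+C|z-b|^2$. So $\Delta_r$ has area $O(r^3)$, and its distance from $Z$ is at least a constant times $r$. By \eqref{eq:size},
\begin{equation}\label{eq:flux}
\sigma(\CC\setminus U_r)<\infty,\qquad\sigma(\Delta_r)\to0\quad\text{as }r\to0 .
\end{equation}
By the triangle inequality $\sigma\le f_*\sigma$, while
$$(f_*\sigma-\sigma)(\CC\setminus U_r)\le\sigma(\Delta_r).$$
Hence $f_*\sigma=\sigma$, and equality holds almost everywhere in the triangle inequality for $f_*q$.

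Let $E$ be the set $\{q\ne0\}$, with a suitable completely invariant null set removed. The equality just proved means that $f(E)\subset E$ and that there is a function $p\colon E\to(0,1]$ with
\begin{equation}\label{eq:p}
q=p\,f^*q\ \text{ on }E,\qquad\sum_{x\in E,\ f(x)=z}p(x)=1\ \text{ for }z\in E .
\end{equation}

Let $\hat E$ be the set of backward orbits $\hat x=(x_0,x_1,\dots)$ in $E$, so that $f(x_{n+1})=x_n$. Define a measure $\hat\sigma$ on $\hat E$ as follows. The point $x_0$ is distributed according to $\sigma$, and, given $x_n$, its preimage $x\in E$ is chosen as $x_{n+1}$ with probability $p(x)$. By \eqref{eq:p} and a change of variables, each $x_n$ has distribution $\sigma$. The shift $S(x_0,x_1,\dots)=(x_1,x_2,\dots)$ is a bijection which preserves $\hat\sigma$.

\begin{lemma}\label{lem:rec}
The shift $S$ is conservative. Moreover, $q=0$ almost everywhere on the set $\mathcal F_0$ of Fatou points which lie in no periodic Siegel disc or Herman ring.
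\end{lemma}

\begin{proof}
Suppose that $\hat W$ has positive measure and that the sets $S^n\hat W$ are pairwise disjoint. Shrinking $\hat W$, we may assume that $x_0\notin U_r$ for all $\hat x\in\hat W$ and all small $r$. By disjointness,
$$\sum_n\hat\sigma\{\hat x\in\hat W:x_n\notin U_r\}\le\sigma(\CC\setminus U_r)<\infty .$$
So almost every $\hat x\in\hat W$ enters $U_r$. At the first entry time, $x_n\in\Delta_r$. Therefore
$$\hat\sigma(\hat W)\le\sum_n\hat\sigma\{\hat x\in\hat W:x_n\in\Delta_r\}\le\sigma(\Delta_r),$$
which contradicts \eqref{eq:flux}.

The Poincar\'e recurrence theorem now applies to $S$ and to $S^{-1}$. In particular, $\sigma$-almost every point is recurrent under $f$. By the classification of periodic Fatou components, the only recurrent points in $\mathcal F_0$ are attracting periodic points.
\end{proof}

\subsection{A critical point is a density point}

In this subsection $B(c,t)$ is a Euclidean disc. If $\sum|e_x|<\infty$, where $x$ runs over a countable set not containing $c$, then
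\begin{equation}\label{eq:small}
\int_{B(c,t)}\Bigl|\sum_x\frac{e_x}{z-x}\Bigr|\,|dz|^2=o(t)\quad\text{as }t\to0 .
\end{equation}
This follows by dominated convergence, since $t^{-1}\int_{B(c,t)}|z-x|^{-1}|dz|^2$ is at most $2\pi$ and tends to $0$ for each $x\ne c$. In particular, for every finite $x\in J\setminus Z$,
\begin{equation}\label{eq:pole}
\int_{B(x,t)}\Bigl|q(z)-\frac{a(x)}{z-x}\Bigr|\,|dz|^2=o(t).
\end{equation}

\begin{lemma}\label{lem:two}
If $y$ has infinite support, then the points of $E\cap J$ with at least two preimages in $E$ form a set of positive area.
\end{lemma}

\begin{proof}
By \eqref{eq:tails} there is a non-preperiodic point $v\in J$ with $a(v)\ne0$. It has only finitely many iterated preimages in $P$. Replacing $v$ by one of them, we may assume that $a=0$ on $f^{-1}(v)$.

Let $c\in f^{-1}(v)$ have local degree $\ell\ge1$. Note that $c$ is a finite point of $J\setminus Z$. For $x\in P\setminus\{c\}$ near $c$, equation \eqref{eq:weight} gives $|a(x)|\le C|x-c|^{\ell-1}|y(x)|$. Hence
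\begin{equation}\label{eq:key}
\sum_{x\ne c}\frac{|a(x)|}{|x-c|^{\ell-1}}<\infty .
\end{equation}
Insert the identity
$$\frac1{z-x}=-\sum_{j=0}^{\ell-2}\frac{(z-c)^j}{(x-c)^{j+1}}+\frac{(z-c)^{\ell-1}}{(x-c)^{\ell-1}}\,\frac1{z-x}$$
into the first sum in \eqref{eq:q}. The other terms of \eqref{eq:q} are holomorphic near $c$. By \eqref{eq:key} and \eqref{eq:small}, there is a polynomial $\Pi_c$ of degree at most $\ell-2$ (zero if $\ell=1$) such that
\begin{equation}\label{eq:taylor}
\int_{B(c,t)}|q-\Pi_c|\,|dz|^2=o(t^\ell).
\end{equation}

Suppose that $\Pi_c=0$ for every $c\in f^{-1}(v)$. Since $\sigma$ is invariant,
$$\sigma(B(v,t))\le\sum_{c\in f^{-1}(v)}\sigma\bigl(B(c,Ct^{1/\ell(c)})\bigr)=o(t).$$
But $\sigma(B(v,t))=2\pi|a(v)|t+o(t)$ by \eqref{eq:pole}. So $\Pi_c\ne0$ for some $c$, and this $c$ is critical.

Near this point, $|\Pi_c(z)|\ge\varepsilon|z-c|^{\ell-2}$ for some $\varepsilon>0$. By \eqref{eq:taylor}, the part of the annulus $t/2<|z-c|<t$ on which $q=0$ has area $o(t^2)$. Thus $c$ is a density point of $E$.

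There is a conformal germ $\iota\ne\mathrm{id}$ fixing $c$ with $f\circ\iota=f$. The point $c$ is also a density point of $\iota^{-1}(E)$, so $E\cap\iota^{-1}(E)$ has positive area. Hence the points with two preimages in $E$ form a set of positive area. Almost all of them lie in $J$, by Lemma~\ref{lem:rec} and because $f$ is injective on the union of the periodic rotation domains.
\end{proof}

\subsection{Branching makes the line field holomorphic}

Write $\sgn z=z/|z|$. Let $\xi=\sgn q$ on $E$ and $\xi=0$ elsewhere. By \eqref{eq:p},
\begin{equation}\label{eq:xi}
\xi(z)=\xi(f^n(z))\,\bigl(\sgn Df^n(z)\bigr)^2\qquad\text{for }z\in E,\ n\ge0 .
\end{equation}

\begin{lemma}\label{lem:hol}
Suppose that the points of $E\cap J$ with at least two preimages in $E$ form a set of positive area. Then there are an open set $\Omega$ meeting $J$ and a holomorphic function $\Phi$ without zeros on $\Omega$ such that $\xi=\sgn\Phi$ almost everywhere on $\Omega$.
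\end{lemma}

\begin{proof}
By the theorems of Lebesgue and Egorov, we can find $\theta<1$ and a bounded set $A\subset E\cap J$ with $\sigma(A)>0$ such that $p\le\theta$ on $E\cap f^{-1}(A)$ and
\begin{equation}\label{eq:egorov}
\sup_{x\in A}\ t^{-2}\int_{|z-x|<t}|\xi(z)-\xi(x)|\,|dz|^2\to0\quad\text{as }t\to0 .
\end{equation}

\emph{Step 1: contraction.} For $z\in E$ put
$$p_n(z)=p(z)p(f(z))\cdots p(f^{n-1}(z)),\qquad\Psi(z)=\frac{\|q(z)\|^{-1/2}}{\dist(z,\Crit)}.$$
The integral $\int\Psi\,d\sigma$ is the integral of $\|q\|^{1/2}/\dist(\cdot,\Crit)$ with respect to spherical area. It is finite by \eqref{eq:size} and H\"older's inequality, since $Z\cap\Crit=\emptyset$ and $1/\dist(\cdot,\Crit)\in L^{3/2}$.

If $n$ is the $j$-th positive time at which $f^n(z)\in A$, then $p_n(z)\le\theta^j$. Since $x_n$ has distribution $\sigma$ and $x_0=f^n(x_n)$, we obtain
\begin{align*}
\int_{\{x_0\in A\}}\sum_{n\ge1}p_n(x_n)^{1/2}\Psi(x_n)\,d\hat\sigma
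&=\int\Psi(z)\sum_{n\ge1:\ f^n(z)\in A}p_n(z)^{1/2}\,d\sigma(z)\\
&\le\sum_{j\ge1}\theta^{j/2}\int\Psi\,d\sigma<\infty .
\end{align*}
Put $\delta_n=\|Df^n(x_n)\|^{-1}$. By \eqref{eq:p}, $\delta_n^2=p_n(x_n)\|q(x_0)\|/\|q(x_n)\|$. So for almost every $\hat x$ with $x_0\in A$,
\begin{equation}\label{eq:sum}
K:=\sum_{n\ge1}\frac{\delta_n}{\dist(x_n,\Crit)}<\infty .
\end{equation}
By Lemma~\ref{lem:rec} we can fix such an orbit for which, in addition, $x_n\in A$ for infinitely many $n$. Note that $\delta_n\to0$.

\emph{Step 2: distortion.} The spherical gradient of $\log\|Df\|$ is at most $C_0/\dist(\cdot,\Crit)$ for some $C_0$. Choose $r>0$ with $4rK\le1$ and $4C_0rK\le\log2$. Let $B_i$ be the spherical disc of radius $2r\delta_i$ around $x_i$. For $i\ge1$, the function $\log\|Df\|$ differs on $B_i$ from its value at $x_i$ by at most $4C_0r\delta_i/\dist(x_i,\Crit)$. These bounds add up to at most $\log2$.

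Let $B_n'$ be the spherical disc of radius $r\delta_n$ around $x_n$. By downward induction on $i=n,\dots,0$, it follows that
$$\|Df^{n-i}\|\le2\delta_i/\delta_n\ \text{ on }B_n',\qquad f^{n-i}(B_n')\subset B_i .$$

\emph{Step 3: blow-up.} For those $n$ with $x_n\in A$, put $G_n(w)=f^n(x_n+\delta_nw)$. Recall that $A$ is bounded. By Step 2, these maps have uniformly bounded spherical derivatives on a fixed disc around $0$. Moreover $G_n(0)=x_0$, and $|G_n'(0)|$ is bounded away from zero.

Pass to a subsequence along which $G_n\to G$ and $\xi(x_n)\to\alpha$, where $|\alpha|=1$. Let $D$ be a small disc around $0$ such that $G$ is finite and univalent near $\overline D$. Then $\xi\circ G_n\to\xi\circ G$ in $L^1(D)$, as one sees by approximating $\xi$ in $L^1$ by continuous functions.

By \eqref{eq:egorov}, $\xi(x_n+\delta_nw)\to\alpha$ in $L^1(D)$. In particular $x_n+\delta_nw\in E$ for all $w\in D$ outside a set whose area tends to zero. For these $w$, \eqref{eq:xi} reads
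$$\xi(x_n+\delta_nw)=\xi(G_n(w))\bigl(\sgn G_n'(w)\bigr)^2 .$$
In the limit, $(\xi\circ G)(\sgn G')^2=\alpha$ almost everywhere on $D$. We take $\Omega=G(D)$, which contains $x_0\in J$, and $\Phi=\alpha\,((G^{-1})')^2$.
\end{proof}

\begin{prop}\label{prop:finite}
The weight $y$ has finite support.
\end{prop}

\begin{proof}
Otherwise Lemmas~\ref{lem:two} and \ref{lem:hol} provide $\Omega$ and $\Phi$. As $\Omega$ meets $J$, we have $f^n(\Omega)\supset J$ for some $n$. By \eqref{eq:tails} there is a point $x\in J\setminus Z$ with $a(x)\ne0$ which is not a critical value of $f^n$.

Let $g$ be a branch of $f^{-n}$ which maps a neighbourhood of $x$ into $\Omega$. The function $\Phi_1=(\Phi\circ g)(g')^2$ is holomorphic and has no zeros. By \eqref{eq:xi}, $q/\Phi_1>0$ almost everywhere near $x$. However, \eqref{eq:pole} gives
$$\int_{B(x,t)}\frac q{\Phi_1}\,|dz|^2=o(t),\qquad\int_{B(x,t)}\Bigl|\frac q{\Phi_1}\Bigr|\,|dz|^2=2\pi\Bigl|\frac{a(x)}{\Phi_1(x)}\Bigr|\,t+o(t),$$
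because $1/(z-x)$ has mean zero on $B(x,t)$. This is a contradiction.
\end{proof}

\subsection{End of the proof}

By Proposition~\ref{prop:finite}, $q$ is meromorphic on $\CC\setminus\Gamma$. We claim that $q\equiv0$ unless $f$ is a flexible Latt\`es map.

Suppose first that $J\ne\CC$. Then the open set $\mathcal F_0$ is non-empty, because $f$ is injective on the union of the periodic rotation domains and $d\ge2$. It is backward invariant, so its closure contains $J$. Every component of $\CC\setminus\Gamma$ meets $J$: if $\Gamma\neq\emptyset$, it contains a boundary component of a Herman ring. So every component meets $\mathcal F_0$, and $q\equiv0$ by Lemma~\ref{lem:rec}.

Suppose now that $J=\CC$ and $q\not\equiv0$. Then $\Gamma=\emptyset$. The rational function $q/f^*q$ is real by \eqref{eq:p}, hence constant, and therefore $f^*q=d\cdot q$. If $q$ had a double pole at a point $b\in Z$ of period $k$, then $(f^k)^*q/q$ would equal $1$ at $b$ rather than $d^k$. So all poles of $q$ are simple. A rational map which has a non-zero meromorphic quadratic differential with only simple poles and with $f^*q=d\cdot q$ is a flexible Latt\`es map, see \cite{DH} and \cite[\S3.5]{McM}. This proves the claim.

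Next we show that $q\equiv0$ forces all coefficients to vanish. In \eqref{eq:q} there is no jump across $\Gamma$, so all $\eta_l$ are zero. There are no double poles, so all $\beta_l$ are zero. There are no simple poles, so $a\equiv0$. By \eqref{eq:weight}, $y$ vanishes at the unmarked points, and thus
$$0=\Lambda(\tau)=\sum_{i=1}^{\nu+\kappa}y(c_i)\bigl(\dot f(c_i)+f'(c_i)\dot c_i\bigr)\qquad\text{for all }\tau\in T .$$
For $i>\nu$, the velocity $\dot c_i$ is free and $f'(c_i)\ne0$, so $y(c_i)=0$. For $i\le\nu$, the bracket is the velocity of the $i$-th critical value. Hence $y=0$ by Theorem~\ref{thm:cv}.

Finally, let $f$ be a flexible Latt\`es map. We have just seen that $y\mapsto q$ is injective on the space of weights with $\Lambda_y=0$, and that each such $q$ satisfies $f^*q=d\cdot q$. The ratio of two non-zero solutions of this equation is an $f$-invariant rational function, hence a constant. This completes the proof of Theorem~\ref{thm:general}. \qed

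\section{The polynomial case}\label{sec:poly}

Let $\Pol$ be the manifold of polynomials of degree $d$ whose $\nu$ finite critical points have multiplicities $\pmb\mu$. We now mark finite points only. In this setting the independence of the $L_c$ alone is due to Levin \cite{Le3}.

\begin{theorem}
Let $f\in\Pol$, and let $c_1,\dots,c_s$ be summable critical points with infinite and pairwise disjoint orbits. On the tangent space to $\Pol\times\C^\kappa$, the differentials of the relations span a space of dimension $\nu+\kappa-\zeta$. The covectors $L_{c_1},\dots,L_{c_s},d\rho_1,\dots,d\rho_\kappa$ are linearly independent modulo this space.
\end{theorem}

\begin{proof}
Regard $f$ as a rational map with one more critical point $c_*$, of multiplicity $d-1$, and pass to an admissible coordinate. Let $R_*$ be the differential of the relation $g(c_*(g))=c_*(g)$. It is the covector of the weight $\mathbf 1_{c_*}$.

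Nearby maps which satisfy this relation are conjugate to polynomials, by M\"obius transformations depending holomorphically on the map. So $\ker R_*$ is spanned by the tangent space to $\Pol\times\C^\kappa$ and the directions of M\"obius conjugacy.

Let $y$ be a weight with $y(c_*)=0$, and suppose that $\Lambda_y+\sum\beta_l\,d\rho_l$ vanishes on the former space. By Lemma~\ref{lem:qc} it vanishes on $\ker R_*$, so it is a multiple of $R_*$. Theorem~\ref{thm:general} then gives $y=0$ and $\beta_l=0$ for all $l$.

Since $f^{-1}(c_*)=\{c_*\}$, Lemma~\ref{lem:W0} shows that the finitely supported weights with $y(c_*)=0$ form a space of dimension $\nu+\kappa-\zeta$, spanned by the weights of relations between the other marked points. The weights $y_{c_1},\dots,y_{c_s}$ are independent modulo this space, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ahl} L.V. Ahlfors, Lectures on quasiconformal mappings, second edition, A.M.S. University Lecture Series 38, 2006.
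\bibitem{Ast} M. Astorg, Summability condition and rigidity for finite type maps, arXiv:1602.05172.
\bibitem{AGMV} M. Astorg, T. Gauthier, N. Mihalache and G. Vigny, Collet, Eckmann and the bifurcation measure, Invent. Math. 217 (2019), 749--797.
\bibitem{Av} A. Avila, Infinitesimal perturbations of rational maps, Nonlinearity 15 (2002), 695--704.
\bibitem{CM1} C. Cabrera and P. Makienko, On the fixed points of the Ruelle operator, arXiv:1503.01430.
\bibitem{CM2} C. Cabrera and P. Makienko, On automorphic measures, Lyapunov exponents, and instability of rational maps, arXiv:2606.10007.
\bibitem{DH} A. Douady and J.H. Hubbard, A proof of Thurston's topological characterization of rational functions, Acta Math. 171 (1993), 263--297.
\bibitem{Ep1} A. Epstein, Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality, arXiv:math/9902158.
\bibitem{Ep2} A. Epstein, Transversality in holomorphic dynamics, manuscript, University of Warwick.
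\bibitem{Led} F. Ledrappier, Quelques propri\'et\'es ergodiques des applications rationnelles, C. R. Acad. Sci. Paris S\'er. I 299 (1984), 37--40.
\bibitem{Le1} G. Levin, On an analytic approach to the Fatou conjecture, Fund. Math. 171 (2002), 177--196.
\bibitem{Le2} G. Levin, Multipliers of periodic orbits in spaces of rational maps, Ergodic Theory Dynam. Systems 31 (2011), 197--243.
\bibitem{Le3} G. Levin, Perturbations of weakly expanding critical orbits, Frontiers in complex dynamics, 163--196, Princeton Univ. Press, 2014.
\bibitem{Le4} G. Levin, Fixed points of the Ruelle--Thurston operator and the Cauchy transform, arXiv:2002.03430.
\bibitem{LSS} G. Levin, W. Shen and S. van Strien, Transversality for critical relations of families of rational maps: an elementary proof, New trends in one-dimensional dynamics, 201--220, Springer Proc. Math. Stat. 285, 2019.
\bibitem{Mak} P. Makienko, Remarks on the Ruelle operator and the invariant line fields problem. II, Ergodic Theory Dynam. Systems 25 (2005), 1561--1581.
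\bibitem{McM} C. McMullen, Complex dynamics and renormalization, Princeton Univ. Press, 1994.
\bibitem{MS} C. McMullen and D. Sullivan, Quasiconformal homeomorphisms and dynamics III, Adv. Math. 135 (1998), 351--395.
\bibitem{Sh} M. Shishikura, On the quasiconformal surgery of rational functions, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 1--29.
\bibitem{Tsu} M. Tsujii, A simple proof for monotonicity of entropy in the quadratic family, Ergodic Theory Dynam. Systems 20 (2000), 925--933.
\end{thebibliography}

\end{document}
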